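# Smooth compactly supported steady Euler flows without axial symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $C^\infty$ compactly supported steady Euler flows in $\mathbb R^3$ that have no continuous Euclidean symmetry, even locally. The support is a solid torus foliated by invariant tori, none of which is a surface of revolution. As magnetic fields, these flows are counterexamples to Grad's conjecture in the whole space, with no wall, external field or current sheet.

## 1. Introduction

We study the steady Euler equations
$$u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0. \tag{1.1}$$
Does compact support force a smooth solution to be symmetric? Solutions with disjoint supports can be added, so the meaningful question concerns local symmetry.

In the plane the answer is no. Enciso, Fernández and Ruiz [1] constructed compactly supported $C^k$ flows that are not locally radial, and Enciso and Fernández [2] recently reached $C^\infty$.

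In $\mathbb R^3$, even the existence of a nonzero smooth compactly supported solution was open until the work of Gavrilov [3]; see also Constantin, La and Vicol [4]. These solutions are axisymmetric and *localizable*, meaning that $u\cdot\nabla p=0$. Peralta-Salas and Slobodeanu [5] proved that analytic localizable flows are axisymmetric, under natural boundary conditions. The non-localizable examples of [6] (piecewise smooth) and [2] (smooth) are also axisymmetric. To my knowledge, every previously known smooth compactly supported solution in $\mathbb R^3$ is assembled from axisymmetric pieces.

In bounded toroidal domains, Grad's conjecture [7, 8] predicted that non-isolated smooth solutions with nested invariant tori are symmetric. It was disproved by Gómez-Serrano, Liehr and Taylor [9] and by Landreman [10]. Enciso, Peñafiel-Tomás and Peralta-Salas [11] obtained counterexamples of every knot type. Those fields do not vanish on the boundary, and do not give compactly supported smooth solutions in $\mathbb R^3$.

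We answer the three-dimensional question.

**Theorem 1.** For every sufficiently large integer $N$ there is a smooth family $(u_\tau,p_\tau)$, $|\tau|<\tau_0$, of solutions of (1.1) in $C_c^\infty(\mathbb R^3)$ such that $u_0$ is axisymmetric and, for $\tau\ne0$, the flow $u=u_\tau$ has the following properties.

1. Its support $\Omega$ is an embedded solid torus. In the interior of $\Omega$, $u$ has no zeros and all streamlines are closed. The Bernoulli function $H=p+|u|^2/2$ has a transversally nondegenerate maximum on a core curve, and no other critical point in the interior. Its other level sets in $\Omega$, including $\partial\Omega$, are nested real-analytic tori.
2. None of these tori is a surface of revolution. No nonzero Killing field of $\mathbb R^3$ commutes with $u$ on a nonempty open subset of $\Omega$.
3. The group of isometries preserving $u$ is the rotation group $C_N$. No orientation-reversing isometry maps $u$ to $\pm u$.

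**Corollary 2.** The equations $\operatorname{curl}\mathbf B\times\mathbf B=\nabla \mathsf p$, $\operatorname{div}\mathbf B=0$ have solutions $\mathbf B\in C_c^\infty(\mathbb R^3)$ with nested toroidal pressure surfaces and no axial, helical or reflection symmetry. They are not isolated modulo similarities and rescalings.

The supports obtained here are unknotted and have large aspect ratio.

**Method.** We choose a straight swirling column with zero net tension and exactly one neutral helical mode besides the translations. We deform the column along this mode and bend it into a large ring. The main difficulty is the free boundary, where the velocity vanishes to infinite order, so that the energy estimate gives no useful control. In Section 4 we recover that control using a Lyapunov function for the radial equations and a tangential radius of analyticity that decreases outwards.

Several ingredients come from earlier work. Bifurcation from a compactly supported symmetric flow is the strategy of [1]. The use of closed streamlines to avoid small divisors goes back to Lortz [12]. Large rings are used in [2, 6, 9], and [2] balances the curvature by adjusting the swirl. The quadratic form of Section 3 is Newcomb's [13]. As in [11], the unknown is a map carrying a fixed vector field, and we use a Nash–Moser scheme with quadratic error [14]. We prove the version of that scheme that we need.

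## 2. Formulation

### Notation

A radius $R>\sqrt2$ and a rational number $k_*<0$ will be chosen in Section 3. Put $\ell=2\pi/|k_*|$ and
$$M=\{(y,z):y\in\mathbb R^2,\ |y|\le R,\ z\in\mathbb R/\ell\mathbb Z\}.$$
Let $(r,\theta)$ be polar coordinates in $y$, and set
$$s=r^2/2,\qquad s_*=R^2/2,\qquad V=\partial_\theta+\partial_z .$$
A prime denotes $d/dr$. On $M$ we identify vector fields and one-forms by the Euclidean metric.

A tensor has *mode* $\mu=(m,k)\in\mathbb Z\times k_*\mathbb Z$ if the Lie derivatives along $\partial_\theta$ and $\partial_z$ multiply it by $im$ and $ik$. We write
$$|\mu|=|m|+|k|,\qquad n=m+k .$$
Thus $L_V=in$ on mode $\mu$. Since $k_*$ is rational, the flow of $V$ is periodic and the nonzero values of $|n|$ are bounded below.

Let $\langle f\rangle$ be the average of $f$ over this flow, and let $\tilde f=f^\sim=f-\langle f\rangle$. We call $f$ *invariant* if $\tilde f=0$ and *oscillating* if $\langle f\rangle=0$. The operator $L_V$ is invertible on oscillating tensors.

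A *profile* is a function $\rho\in C^\infty([0,s_*])$, positive on $[0,s_*)$, with two properties:

* $P(s)=\int_s^{s_*}\rho$ is a constant multiple of $e^{-1/(s_*-s)}$ near $s_*$;
* with $B=-\rho'/\rho$, one has
$$\Gamma:=(1+r^2)B/r-4>\tfrac12\quad\text{on }[0,R). \tag{2.1}$$

The function $\nu=P/\rho$ is smooth and equals $(s_*-s)^2$ near $s_*$. Define
$$\mathcal D\chi=\rho^{-1}d(P\chi)=\nu\,d\chi-\chi\,ds,\qquad \mathcal T(\rho)=\int_0^{s_*}(1-s)\rho\,ds .$$
The straight column is $u=\sqrt\rho\,V$, $p=-P$. Its axial momentum flux is $2\pi\mathcal T(\rho)$.

### The equations

On the region $1+\varepsilon x_1>0$ of $\mathbb R^2\times\mathbb R/\ell\mathbb Z$, consider the flat metric
$$\mathsf g_\varepsilon=dx_1^2+dx_2^2+(1+\varepsilon x_1)^2dx_3^2 .$$
For $a=(a_1,a_2)$ we introduce an auxiliary potential, to be removed at the end:
$$\Pi_a(x)=a_1x_1+a_2(x_1\cos k_*x_3-x_2\sin k_*x_3).$$
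The unknown is $Y=(\xi,\tilde\chi,c,a)$, where $\xi$ is a vector field on $M$, $\tilde\chi$ is an oscillating function, and $c$ is a constant. Put
$$X=\mathrm{id}+\xi,\qquad \chi=1+\tilde\chi,\qquad g=X^*\mathsf g_\varepsilon,\qquad J=(1+\varepsilon X_1)\det DX,$$
$$\alpha=g(V,\cdot),\qquad \beta=L_V\alpha-d\big(\tfrac12\alpha(V)-\Pi_a\circ X\big).$$
We shall solve $\mathcal F(Y)=0$, where
$$\mathcal F_1=\tilde J,\qquad \mathcal F_2=\tilde\beta-\mathcal D\tilde\chi,\qquad \mathcal F_3=\big\langle\tfrac12\alpha(V)-\Pi_a\circ X\big\rangle-s-\tfrac12-c .$$
When $\varepsilon=0$, we have $\mathcal F(0)=0$ for every profile. In general,
$$\beta-\mathcal D\chi=\mathcal F_2-d\mathcal F_3. \tag{2.2}$$

**Lemma 3.** Suppose that $Y$ is real, $\xi$ is small in $C^1$, and $\mathcal F(Y)=0$. Then
$$u=X_*(\sqrt\rho\,V),\qquad p=-(P\chi)\circ X^{-1},$$
extended by zero, are smooth. In the metric $\mathsf g_\varepsilon$ they satisfy
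$$\operatorname{div}u=0,\qquad \nabla_uu+\nabla p=-(\rho\circ X^{-1})\nabla\Pi_a. \tag{2.3}$$

*Proof.* The map $X$ is an embedding, and $\sqrt\rho$ and $P$ vanish to infinite order at $s_*$. This gives smoothness. The first equation follows from $VJ=V\rho=0$. The one-form $g$-dual to $\nabla^g_VV$ is $L_V\alpha-\frac12d(\alpha(V))$. Hence the second equation pulls back to $\rho\beta=d(P\chi)$, which holds by (2.2). ∎

## 3. Choice of the column

Let $\mathcal H$ be the Hilbert space of functions on $(0,R)$ with
$$\|v\|_{\mathcal H}^2=\int_0^R\rho\big(r^2|v'|^2+(1+rB)|v|^2\big)r\,dr<\infty .$$
For $(m,k)\in\mathbb Z\times\mathbb R$, $(m,k)\neq0$, put $\Delta=m^2+k^2r^2$ and
$$W_{m,k}(v)=\int_0^R\rho\Big(\frac{|nrv'+(k-m)v|^2}{\Delta}+(n^2-4+rB)|v|^2\Big)r\,dr. \tag{3.1}$$
Since $\rho B=-\rho'$, this expression is linear in $\rho$. We write $W^\rho$ to show the dependence, and $W_k=W_{1,k}$. A form is called *positive* if it is strictly positive on every nonzero vector.

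Suppose $m\ne0$ and put $\omega=k^2r^2/\Delta\in[0,1)$. Expand the square in (3.1), integrate the cross term $(k^2-m^2)\rho r^2(|v|^2)'/\Delta$ by parts, and use $1/\Delta=(1-\omega)/m^2$. This gives
$$W_{m,k}(v)=\int_0^R\rho\Big(\frac{n^2r^2}{\Delta}|v'|^2+G|v|^2\Big)r\,dr, \tag{3.2}$$
$$G=\Gamma\omega+n^2\Big(1-\frac{(1-\omega)(1-2\omega)}{m^2}\Big)-\frac{4n}{m}\,\omega(1-\omega).$$
The boundary terms vanish along suitable sequences, because $v\in\mathcal H$ while $\int_0dr/r$ and $\int^RB\,dr$ diverge. For $m=1$,
$$G=\omega\big[(1-\omega)(\Gamma+3n^2-4n)+\omega(\Gamma+n^2)\big]. \tag{3.3}$$

**Lemma 4.** For every profile the following hold.

(a) If $|m|\ge2$, or if $m=0$ and $v(0)=0$, then $W_{m,k}(v)\ge\frac14n^2\int\rho|v|^2r\,dr$.

(b) $W_k$ is positive for $k\le-7/8$, and $W_k-W_{-k}$ is positive for $k>0$.

(c) For $k\neq-1$, $W_k$ is the sum of a coercive form and a compact form on $\mathcal H$. If it is nonnegative but not positive, its kernel is spanned by one function $v$. This function is positive on $[0,R)$ and satisfies
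$$v=1+v_2r^2+O(r^4),\qquad 8n^2v_2=k^2(\Gamma(0)+3n^2-4n). \tag{3.4}$$

*Proof.* (a) For $|m|\ge2$ we have $G\ge\frac12\omega+\frac34n^2-2|n|\omega(1-\omega)$. Moreover,
$$2|n|\omega(1-\omega)\le\tfrac12n^2+2\omega^2(1-\omega)^2\le\tfrac12n^2+\tfrac8{27}\omega .$$
Thus $G\ge n^2/4$. For $m=0$, use $|v'+v/r|^2\ge(|v|^2)'/r$ in (3.1) and integrate by parts. The result is $W_{0,k}(v)\ge\int\rho(n^2+\Gamma)|v|^2r\,dr$.

(b) If $n\le1/8$, then $\Gamma+3n^2-4n>0$, and (3.3) applies. Also, by (3.2) and (3.3),
$$W_k(v)-W_{-k}(v)=4k\int\rho\big(r^2|v'|^2/\Delta+\omega|v|^2\big)r\,dr .$$

(c) The form $\int\rho|v|^2r^3dr$ is compact on $\mathcal H$. Indeed, $r^2/(1+rB)\to0$ at both endpoints, and Rellich's theorem applies in between.

Since $G\ge-Cr^2$, adding a multiple of this form to $W_k$ controls $\int\rho(|v'|^2+|v|^2)r^3dr$. That integral controls $\|v\|^2_{\mathcal H}$, by Hardy's inequality near $0$ and the identity $\int\rho Br^4|v|^2dr=\int\rho(r^4|v|^2)'dr$ near $R$.

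Suppose $W_k\ge0$. A kernel element solves
$$n^2(\rho r^3v'/\Delta)'=\rho rGv .$$
By (3.2), its modulus is also in the kernel. ODE uniqueness shows that a nonzero kernel element has no zeros in $(0,R)$, so the kernel is one-dimensional.

The flux $\rho r^3v'/\Delta$ has a limit at $0$, which vanishes because $v\in\mathcal H$. Integrating from $0$, with $G=O(r^2)$, shows that $v$ is continuous at $0$ and that $v(0)=0$ would force $v\equiv0$. It also gives (3.4), with $v'=2v_2r+O(r^3)$. ∎

By (c), positivity is an open condition when $k\ne-1$. Also, $W_0\ge0$, and its kernel consists of the constants.

**Proposition 5.** There are $R>\sqrt2$, a profile $\rho$ with $\mathcal T(\rho)=0$, a rational $k_*\in(-7/8,0)$, and $\varsigma_2\in C_c^\infty(0,s_*)$ such that:

* $W_{k_*}$ is nonnegative, with kernel spanned by a function $v_*>0$;
* $W_{jk_*}$ is positive for every integer $j\ne0,1$;
* $\mathcal T(\varsigma_2)=0$ and $W_{k_*}^{\varsigma_2}(v_*)<0$.

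*Proof.* **Zero tension.** Consider profiles of the form $(1+2s)^{-7/3}\phi(s)$, where $\phi$ is nonincreasing and equals $1$ near $0$. For fixed $s_*$ they form a convex set, and they satisfy $\Gamma\ge\Gamma(0)=2/3$. We have
$$\int_0^\infty(1-s)(1+2s)^{-7/3}ds=-\tfrac3{16}.$$
So for large $s_*$ one such profile has $\mathcal T<0$. Another, with $\phi$ concentrated near $0$, has $\mathcal T>0$. A convex combination $\rho_0$ has $\mathcal T(\rho_0)=0$.

**A neutral mode.** Integration by parts gives $\int\rho_0\Gamma r^3dr=2\int\rho_0r\,dr$. For $m=1$ we have $3n^2-4n=-1+2k+3k^2$. Hence (3.3) gives
$$W_k^{\rho_0}(1)=2k^2\mathcal T(\rho_0)+2k^3\int\rho_0r^3dr+O(k^4),$$
which is negative for small $k<0$.

Let $k_0\in(-7/8,0)$ be the least $k$ for which $W_k^{\rho_0}$ is not positive. At $k_0$ the form is nonnegative and has a kernel function $v$. By (3.2), $G$ must be negative somewhere: it cannot vanish identically, since $\Gamma\to\infty$ at $R$. As $\Gamma\ge\Gamma(0)$, formulas (3.3) and (3.4) imply $v_2<0$.

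**Moving the neutral wavenumber.** Take $k=k_0$. For $\varsigma\in C_c^\infty(0,s_*)$, formula (3.2) gives $W^\varsigma_{k}(v)=\int\varsigma E\,dr$, where
$$E=\frac{n^2r^3v'^2}{\Delta}+r\omega\big[n^2(3-2\omega)-4n(1-\omega)-4\big]v^2+\big((1+r^2)\omega v^2\big)'.$$
Expanding at zero,
$$E=k^2(2r-r^3)+k^2(2k-k^2+8v_2)r^3+O(r^5).$$
Here $2k-k^2+8v_2<0$, so $E$ is not a multiple of $2r-r^3$. Since $2\mathcal T(\varsigma)=\int\varsigma(2r-r^3)dr$, we can choose $\varsigma_2$ with $\mathcal T(\varsigma_2)=0$ and $W_{k_0}^{\varsigma_2}(v)<0$.

Choose $t_1>0$ so small that $\rho_t=\rho_0+t\varsigma_2$ is a profile for $0\le t\le t_1$. The space $\mathcal H$ does not depend on $t$. Choose a rational $k_1<k_0$ so close to $k_0$ that $W_{k_1}^{\rho_{t_1}}(v)<0$.

At $t=0$, all the forms $W_{jk_1}^{\rho_t}$ with $j\ge1$ are positive. By Lemma 4(b), only finitely many can lose positivity. Let $t_*\in(0,t_1]$ be the first time that one does, and let $j$ be the largest index that does so at $t_*$. Set $\rho=\rho_{t_*}$ and $k_*=jk_1$.

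The first two assertions now hold, using Lemma 4(b) for negative multiples of $k_*$. Finally,
$$t_*W_{k_*}^{\varsigma_2}(v_*)=-W_{k_*}^{\rho_0}(v_*)<0.\qquad∎$$

Fix these data. Choose $\varsigma_1\in C_c^\infty(0,s_*)$ with $\mathcal T(\varsigma_1)=1$, and for small $\lambda=(\lambda_1,\lambda_2)$ put
$$\rho_\lambda=\rho+\lambda_1\varsigma_1+\lambda_2\varsigma_2 .$$
From now on $\mathcal F$ is formed with $\rho_\lambda$. The associated objects are written $\nu_\lambda,\mathcal D_\lambda$; without a subscript they refer to $\lambda=0$.

We call the four modes $\pm(1,0)$ and $\pm(1,k_*)$ *exceptional*.

## 4. The linear problem on the straight column

For a mode $\mu$ with $n\ne0$, consider the system
$$-n^2\zeta+2in\,e_3\times\zeta-\nabla h-\mathcal D\psi+a_\mu\nabla\big(re^{i(m\theta+kz)}\big)=f,\qquad \operatorname{div}\zeta=f_0. \tag{4.1}$$
Here $h=\zeta(s)=r\zeta_r$. The unknown constant $a_\mu$ is present only for the exceptional modes. Put
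$$w=w_\mu=e^{\sigma|\mu|(1+s_*-s)},\qquad \Lambda=\Lambda_\mu=(1+|\mu|)^5,$$
$$F=(f_0,\,-n^{-2}f),\qquad U=(\zeta,\,-n^{-2}\nu\psi).$$
In this section integrals are over $(0,R)$ with measure $r\,dr$, unless indicated otherwise. We write $\|\cdot\|$ for the corresponding $L^2$ norm and $\|f\|_\rho=\|\sqrt\rho f\|$. Finally, set
$$N_l(f)=\sum_{i\le l}\Lambda^{l-i}\|w\nabla_y^if\|,\qquad N_{-1}=0 .$$

**Proposition 6.** For a sufficiently small fixed $\sigma>0$, system (4.1) with smooth data has a solution that is smooth on $M$, depends linearly on the data, and satisfies
$$\|w\nabla_y^lU\|\le C\|w\nabla_y^lF\|+C_l\Lambda N_{l-1}(F)\qquad(l\ge0), \tag{4.2}$$
$$N_l(\psi)\le C_l\Lambda N_l(F),\qquad |a_\mu|\le C\|F\| .$$
The constants are independent of $\mu$, and $C$ is also independent of $l$.

*Proof.* We first treat existence and the case $l=0$. Subtracting $f_0V/(in)$ from $\zeta$ changes $f$ by $O(|n||f_0|)$ and leaves $h$ unchanged. So in Steps 1–4 we assume $f_0=0$.

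Put $q=-\nu\psi$ and $\varphi=q-h$. Since $-\mathcal D\psi=\rho^{-1}d(\rho q)$, the equation without the multiplier becomes
$$-n^2\zeta+2in\,e_3\times\zeta+\nabla\varphi-B(\varphi+h)e_r=f. \tag{4.3}$$

**Step 1: weak solutions.** Let $\mathcal V_\mu$ be the space of divergence-free fields of mode $\mu$ with finite norm
$$\|\zeta\|_{\mathcal V}^2=\int\rho\big(n^2|\zeta|^2+rB|\zeta_r|^2\big).$$
Testing (4.3) against $\rho$ times such fields gives $Q(\zeta,\cdot)=-(f,\cdot)_\rho$, where $Q$ is the Hermitian form
$$Q(\zeta)=\int\rho\big(|n\zeta_\theta-2i\zeta_r|^2+n^2|\zeta_z|^2+(n^2-4+rB)|\zeta_r|^2\big).$$
The quantity $Q(\zeta)+4\|\zeta_r\|_\rho^2$ is comparable to $\|\zeta\|_{\mathcal V}^2$, uniformly in $\mu$.

Write $\zeta_r=v(r)e^{i(m\theta+kz)}$. The divergence constraint reads
$$h'=-i(m\zeta_\theta+kr\zeta_z). \tag{4.4}$$
It shows that $v\in\mathcal H$, and that $v(0)=0$ if $m=0$. By Cauchy–Schwarz it also gives
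$$|n\zeta_\theta-2i\zeta_r|^2+n^2|\zeta_z|^2\ge|nrv'+(k-m)v|^2/\Delta. \tag{4.5}$$
Thus $Q(\zeta)\ge W_{m,k}(v)$. When $m\ne0$, each $v\in\mathcal H$ comes from exactly one $\zeta\in\mathcal V_\mu$ for which equality holds in (4.5).

For nonexceptional modes we obtain $Q(\zeta)\gtrsim\|\zeta_r\|_\rho^2$ uniformly:

* for $|m|\ne1$, by Lemma 4(a);
* for $|n|\ge3$, directly from the definition of $Q$;
* for the finitely many remaining modes, by Proposition 5, Lemma 4(c) and $W_{-m,-k}=W_{m,k}$.

Hence $Q$ is uniformly coercive on these $\mathcal V_\mu$, and Lax–Milgram applies.

For an exceptional mode, $Q$ is nonnegative and coercive modulo a compact form. Its kernel is spanned by a field $\zeta^\mu$ whose radial coefficient $v$ is positive. We have
$$\big(\nabla(re^{i(m\theta+kz)}),\zeta^\mu\big)_\rho=\int\rho Brv>0. \tag{4.6}$$
So exactly one $a_\mu$ makes the problem solvable. We take the solution orthogonal to $\zeta^\mu$, and absorb the multiplier term into $f$.

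**Step 2: smoothness.** By de Rham's lemma, the weak solution satisfies (4.3) for some $\varphi\in H^1_{\rm loc}$ of mode $\mu$. We shall use the identity
$$\nabla_yh=y\operatorname{div}_y\zeta+im\,e_3\times\zeta. \tag{4.7}$$
Suppose that $\zeta\in H^l_{\rm loc}$ in $\{r<R\}$, including the axis. Since $\operatorname{div}_y\zeta=-ik\zeta_z$, equations (4.7) and (4.3) give $h,\varphi,\zeta_z\in H^{l+1}_{\rm loc}$. The planar curl of (4.3) gives $\operatorname{curl}_y\zeta\in H^l_{\rm loc}$. Hence $\zeta\in H^{l+1}_{\rm loc}$, and interior smoothness follows.

Put $K^2=\Delta/r^2\gtrsim|\mu|^2$. The tangential components of (4.3) are
$$n^2\zeta_\theta=(2inh+im\varphi)/r-f_\theta,\qquad n^2\zeta_z=ik\varphi-f_z. \tag{4.8}$$
In particular,
$$|\mu||\varphi|\lesssim n^2|\zeta|+|f|. \tag{4.9}$$
Substituting (4.8) into (4.4) and into the radial component of (4.3) gives
$$h'=c_1h+\kappa\varphi+F_1,\qquad \varphi'=(B-c_1)\varphi+B_1h+F_2, \tag{4.10}$$
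where
$$c_1=\frac{2m}{nr},\quad \kappa=\frac{rK^2}{n^2},\quad B_1=B+\frac{n^2-4}{r},\quad |F_1|\le\frac{rK|f|}{n^2},\quad |F_2|\lesssim|f| .$$

Fix $\mu$ and work near $R$. Both $h'$ and $q'-Bq$ are affine functions of $(h,q)$, with coefficients smooth up to $R$. Wherever $Z=|q|^2-|h|^2-1$ is positive, it therefore satisfies $Z'\ge(2B-C_\mu)Z$.

If $Z$ were positive at a point close to $R$, we would get $|q|\gtrsim1/\rho$ from that point on. This contradicts $\|q\|_\rho<\infty$, which follows from (4.9). Thus $Z\le0$ near $R$, and Gronwall's inequality shows that $h$ and $q$ are bounded.

Set $\psi=-q/\nu$. Then $P\psi\to0$ at $R$, and $\gamma:=\nu\psi_s-\psi=-(q'-Bq)/r$ is affine in $(h,q)$ with smooth coefficients. Integrate $(P\psi)_s=\rho\gamma$. In the variable $x=s_*-s$, the result is
$$\psi(x)=-\int_0^\infty e^{-t}\,\gamma\Big(\frac{x}{1+tx}\Big)dt. \tag{4.11}$$
So $\psi$ is bounded and $h,q$ are continuous up to $R$. If $h,q\in C^l$, then $\gamma,\psi\in C^l$. The equation for $h'$ and the identity $q_s=-\gamma-(1+\nu_s)\psi$ then give $h,q\in C^{l+1}$. Together with (4.8), this proves smoothness on $M$.

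**Step 3: an estimate with weight $\rho$.** We claim that
$$n^2\|w\zeta\|_\rho+|\mu|\|w\varphi\|_\rho\lesssim\|wf\|_\rho. \tag{4.12}$$
For the exceptional modes this follows from Step 1 and (4.9).

For the others, note that $\operatorname{div}(w\zeta)=w'\zeta_r$ and $|w'|\lesssim\sigma Kw$. Adding a tangential field of size $O(\sigma w|\zeta|)$ therefore makes $w\zeta$ divergence-free. For small $\sigma$, coercivity gives $Q(w\zeta)\gtrsim n^2\|w\zeta\|^2_\rho$. Testing (4.3) against $\rho w^2\bar\zeta$ gives
$$Q(w\zeta)=-\int\rho w^2f\cdot\bar\zeta-\int\rho(w^2)'\varphi\bar\zeta_r .$$
By (4.9), the last integral is $O(\sigma)(n^2\|w\zeta\|_\rho+\|wf\|_\rho)\|w\zeta\|_\rho$. This proves (4.12).

**Step 4: removing the weight $\rho$.** Work on $[r_1,R)$, where $r_1>1$ is close to $R$, is independent of $\mu$, and is such that $rB\ge8$ there. Put
$$\vartheta=B/B_1\in(0,2],\qquad h_1=h+\vartheta\varphi,$$
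$$E=\operatorname{Re}(\varphi\bar h)+\tfrac12\vartheta|\varphi|^2=\operatorname{Re}(\varphi\bar h_1)-\tfrac12\vartheta|\varphi|^2 .$$
From (4.10),
$$E'=B_1|h_1|^2+\big(\kappa-c_1\vartheta+\tfrac12\vartheta'\big)|\varphi|^2+\operatorname{Re}(F_1\bar\varphi+F_2\bar h_1).$$
Let $\hat w=w^2e^{-16r}$. Then $\hat w'=-2\gamma_1\hat w$ with $\gamma_1=\sigma|\mu|r+8$, and
$$-2\gamma_1E=\gamma_1\vartheta|\varphi|^2-2\gamma_1\operatorname{Re}(\varphi\bar h_1).$$

Since $|n|\lesssim K$, the function $\kappa$ is bounded below uniformly in $\mu$. The three terms of unfavourable sign are controlled as follows.

* Since $|c_1|\le2\sqrt\kappa$, we have $|c_1|\vartheta\le\kappa/4+8\vartheta\le\kappa/4+\gamma_1\vartheta$.
* Near $R$ we have $(rB)'>0$ and $(rB)'/(rB)^2\to0$. So, for $r_1$ close to $R$,
$$\vartheta'=\frac{(n^2-4)(rB)'}{(rB+n^2-4)^2}\ge-\frac{16(rB)'}{(rB)^2}\ge-\frac\kappa2 .$$
* We have $\kappa B_1\ge K^2+\kappa B/2\ge16\gamma_1^2$ for small $\sigma$ and $r_1$ close to $R$. Hence $2\gamma_1|\varphi||h_1|\le\frac14(\kappa|\varphi|^2+B_1|h_1|^2)$.

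Now fix $\sigma$ and $r_1$. Since $|F_1|^2/\kappa+|F_2|^2/B_1\lesssim|f|^2/n^2$, we obtain
$$(\hat wE)'\ge\hat w\Big(\tfrac18\kappa|\varphi|^2+\tfrac18B_1|h_1|^2-Cn^{-2}|f|^2\Big).$$
At $R$ we have $\varphi=-h$ and $\vartheta=1$, so $E(R)=-|h(R)|^2/2\le0$.

Multiply by a fixed cutoff that vanishes at $r_1$ and equals $1$ on $[r_2,R]$, where $r_1<r_2<R$, and integrate in $r$. The cutoff error is controlled by (4.12). On $[r_2,R]$ we get
$$|\mu|\|w\varphi\|+n^2\|wh_1\|\lesssim\|wf\|,$$
and therefore $|n|\|wh\|\lesssim\|wf\|$. By (4.8) and (4.12), on the whole interval,
$$|\mu|\|w\varphi\|+n^2\|w(\zeta_\theta,\zeta_z)\|\lesssim\|wf\| .$$

To estimate $\zeta_r$ with the same power of $n$, we use that $w$ decreases. Integrating $(w^2|h|^2)'$ from $0$ to $R$ and using (4.4) gives
$$\sigma\|wh\|^2\le C\|w(\zeta_\theta,\zeta_z)\|\,\|w\zeta_r\| .$$
For $r\ge1$ we have $|\zeta_r|\le|h|$, and (4.12) controls the region $r\le1$. Hence $n^2\|w\zeta_r\|\lesssim\|wf\|$. This proves (4.2) for $l=0$.

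**Step 5: derivatives.** We allow $f_0\ne0$ again. Implicit constants in this step may depend on $l$. First,
$$N_l(\psi)\lesssim|\mu|^2N_l(\mathcal D\psi). \tag{4.13}$$
To see this, split at $s_*-s=c_0/|\mu|$, with $c_0$ small and fixed. In the inner part, use $\psi=(\mathcal D\psi)(V)/(in\nu)$ and $|\nabla_y^j(1/\nu)|\lesssim|\mu|^{j+2}$.

In the outer part, $w$ is comparable to a constant, and the operator (4.11) is bounded on each Sobolev space. Indeed, $x\mapsto x/(1+tx)$ maps that interval into itself, and its derivatives and the reciprocal of its first derivative grow at most polynomially in $t$. This proves (4.13).

Put $\mathcal N=N_l(\zeta)+N_l(F)$. By (4.7) and $\operatorname{div}_y\zeta=f_0-ik\zeta_z$,
$$N_l(\nabla h)+N_l(\operatorname{div}_y\zeta)\lesssim|\mu|\mathcal N .$$
Equation (4.1) then gives $N_l(\mathcal D\psi)\lesssim|\mu|^2\mathcal N$. We have the identity
$$d(\nu\psi)=\mathcal D\psi+(1+\nu_s)\psi\,ds. \tag{4.14}$$
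With (4.13), it gives $N_l(\psi)+N_l(\nabla(\nu\psi))\lesssim|\mu|^4\mathcal N$.

The planar curl of $\mathcal D\psi$ is $im(1+\nu_s)\psi$. Thus the planar curl and the $z$-component of (4.1) yield
$$N_l\big(\operatorname{curl}_y(\zeta+n^{-2}f)\big)+N_l\big(\nabla_y(\zeta_z+n^{-2}f_z)\big)\lesssim\Lambda\mathcal N .$$

For a planar field $\mathbf v$ on the disc, the difference between $\|\nabla\mathbf v\|^2$ and $\|\operatorname{div}\mathbf v\|^2+\|\operatorname{curl}\mathbf v\|^2$ is bounded by $C\oint|\mathbf v||\partial_\theta\mathbf v|$. Apply this with $\mathbf v$ equal to $w$ times an $l$-th Cartesian derivative of the planar part of $\zeta$. Its angular frequencies are at most $|m|+l+1$. By the trace inequality, the boundary term is at most $\frac12\|\nabla\mathbf v\|^2+C_l|\mu|^2\|\mathbf v\|^2$.

Summing the squares over all $l$-th derivatives, we conclude that
$$\|w\nabla_y^{l+1}U\|\le C\|w\nabla_y^{l+1}F\|+C_l\Lambda\mathcal N,$$
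with $C$ independent of $l$. Induction completes the proof. ∎

The solution operators commute with complex conjugation and with the involution
$$I(y_1,y_2,z)=(y_1,-y_2,-z),$$
both of which exchange $\mu$ and $-\mu$. This follows from the uniqueness in Step 1.

Step 2 also applies to the kernel element of mode $(1,k_*)$. Its real part is a smooth $I$-symmetric pair $(\zeta_*,\psi_*)$ with
$$\zeta_{*,r}=v_*(r)\cos(\theta+k_*z),\qquad \min_{[0,R]}v_*>0. \tag{4.15}$$
Only positivity at $R$ remains to be checked. For the homogeneous system (4.10), we have $(|h|^2+|q|^2)'\ge-C(|h|^2+|q|^2)$ near $R$, because $B\ge0$. Since $q(R)=0$, the condition $h(R)=0$ would force the solution to vanish.

## 5. An approximate inverse near the column

### Function spaces

For a tensor $f=\sum f_\mu$ on $M$, define
$$[f]_{i,j}^2=\sum_\mu\Lambda_\mu^{2j}\|w_\mu\nabla_y^if_\mu\|^2,\qquad \|f\|_l=\sum_{i+j\le l}[f]_{i,j}.$$
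We work with complex tensors for which all these norms are finite. They are smooth on $M$, and they and their derivatives are analytic in $(\theta,z)$ for each $r$. Differentiation loses one index. Averaging, and $L_V^{-1}$ on oscillating tensors, are bounded on every $[\cdot]_{i,j}$ with uniform constants.

The square $\|f\|_l^2$ is equivalent to $\sum_\mu\sum_{i\le l}\Lambda_\mu^{2(l-i)}\|w_\mu f_\mu\|_{H^i_y}^2$. Take standard $O(2)$-equivariant smoothing operators $S_t^0$ on the disc, and put
$$S_tf=\sum_{\Lambda_\mu\le t}w_\mu^{-1}S_t^0(w_\mu f_\mu).$$
Then, for $t\ge1$,
$$\|S_tf\|_{l+j}\le C_{l,j}t^j\|f\|_l,\qquad \|f-S_tf\|_l\le C_{l,j}t^{-j}\|f\|_{l+j}.$$
In particular, the usual interpolation inequalities hold.

Let $T:F\mapsto U$ be the operator of Proposition 6, summed over the oscillating modes. For sufficiently small $\delta_l>0$, estimate (4.2) shows that the equivalent norm $|f|_l=\sum_{i\le l}\delta_l^i[f]_{i,l-i}$ satisfies
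$$|TF|_l\le C|F|_l. \tag{5.1}$$
For products, including contractions, we have
$$|AU|_l\le C\|A\|_3|U|_l+C_l\|A\|_{l+3}\|U\|_0. \tag{5.2}$$
In both inequalities $C$ is independent of $l$.

To prove (5.2), note that
$$w_{\mu_1+\mu_2}\le w_{\mu_1}w_{\mu_2},\qquad \Lambda_{\mu_1+\mu_2}^j\le2\Lambda_{\mu_2}^j+C_j\Lambda_{\mu_1}^j,\qquad \sum_\mu\|w_\mu A_\mu\|_{L^\infty}\le C\|A\|_3 .$$
Leibniz's rule and Young's convolution inequality give
$$|AU|_l\le C\|A\|_3|U|_l+C_l\sum_{j<l}\|A\|_{l-j+3}\|U\|_j .$$
By interpolation, the last sum is at most $\delta\|A\|_3\|U\|_l+C_{l,\delta}\|A\|_{l+3}\|U\|_0$ for any $\delta>0$. This proves (5.2).

From now on, $\xi$, $\tilde\chi$ and the values of $\mathcal F$ are required to be $I$-symmetric. This is consistent, because $I$ preserves $\mathsf g_\varepsilon$ and $\Pi_a$ and reverses both $V$ and $\alpha$. We work in a neighborhood
$$\|Y\|_d+|\varepsilon|+|\lambda|<\delta. \tag{5.3}$$
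The integer $d$ may be increased, and $\delta$ decreased, finitely many times.

By (5.2), sums, products, derivatives, averages, and convergent power series in small quantities are holomorphic operations with tame bounds. Hence $\mathcal F$ is holomorphic, its first two derivatives are bounded from $\|\cdot\|_d$ to $\|\cdot\|_0$, and
$$\|\mathcal F(Y)\|_l\le C_l(1+\|Y\|_{l+d}). \tag{5.4}$$
The same bound holds for all coefficients in the next proof.

**Proposition 7.** On (5.3) there are linear operators $\mathcal R(Y)$, holomorphic in $(Y,\varepsilon,\lambda)$, such that
$$\|\mathcal R(Y)f\|_l\le C_l\big(\|f\|_{l+d}+\|Y\|_{l+d}\|f\|_d\big), \tag{5.5}$$
$$\|D\mathcal F(Y)\mathcal R(Y)f-f\|_0\le C\|\mathcal F(Y)\|_d\|f\|_d. \tag{5.6}$$
Here $f=(f_1,f_2,f_3)$, with $f_1,f_2$ oscillating and $f_3$ invariant.

*Proof.* **The linearization.** Denote variations by dots, and write $\dot\xi=DX\,\eta$. Then $\dot g=L_\eta g$, and so
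$$\dot J=\operatorname{div}(J\eta),\qquad \dot\alpha=gL_V\eta+i_\eta d\alpha+d(\alpha(\eta)),\qquad \dot\alpha(V)=\eta(\alpha(V))+2\alpha(L_V\eta).$$
Consequently,
$$\begin{aligned}
\dot{\mathcal F}_1&=(\operatorname{div}(J\eta))^\sim,\\
\dot{\mathcal F}_2&=L_V(gL_V\eta+i_\eta d\alpha)+d\big(\beta(\eta)+\Pi_{\dot a}\circ X\big)^\sim-\mathcal D_\lambda\dot\chi,\\
\dot{\mathcal F}_3&=-\langle\beta(\eta)+\Pi_{\dot a}\circ X\rangle-\dot c .
\end{aligned} \tag{5.7}$$
At $(Y,\varepsilon,\lambda)=0$ we have $i_\eta d\alpha=2e_3\times\eta$ and $\beta=-ds$. There the first two lines are the left sides of (4.1), with $\zeta=\tilde\eta$ and $\psi=\dot\chi$.

We seek $\eta$ in the form
$$\eta=\zeta/\chi+\eta_0,$$
with $\zeta$ oscillating and $\eta_0$ invariant. Put
$$h=\zeta(s),\quad h_0=\eta_0(s),\quad b=\zeta(\chi)/\chi,\quad \hat\beta=\mathcal D_\lambda\chi,\quad \mathcal E=\beta-\hat\beta .$$
Note that $L_V(i_{\eta_0}d\alpha)=i_{\eta_0}d\beta$. After this substitution, replace $\beta$ by $\hat\beta$ and $J$ by $\langle J\rangle$ in (5.7). The error is
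$$\Big((\operatorname{div}(\mathcal F_1\eta))^\sim,\ \ i_{\eta_0}d\mathcal E+d(\mathcal E(\eta))^\sim,\ \ -\langle\mathcal E(\eta)\rangle\Big). \tag{5.8}$$
By (2.2), it is bilinear in $\mathcal F(Y)$ and $(\eta,\eta_0)$. It therefore suffices to solve the modified equations exactly, with bounds of the form (5.5).

**Reduction to the model.** We have $\langle\hat\beta\rangle=-ds$ and $\hat\beta(\zeta/\chi)=\nu_\lambda b-h$. For an invariant function $e$, define
$$\mathcal Ce=(\partial_s\nu_\lambda)\,e\,d\tilde\chi-\tilde\chi\,de .$$
Direct differentiation gives
$$(L_{\eta_0}\hat\beta)^\sim=\mathcal D_\lambda(\eta_0(\chi))+\mathcal Ch_0,$$
$$\mathcal C(\nu_\lambda e)=-\mathcal D_\lambda(e\tilde\chi)+(1+\partial_s\nu_\lambda)\,e\,\mathcal D_\lambda\tilde\chi .$$
The third modified equation is
$$h_0=\nu_\lambda\langle b\rangle+\dot c+\langle\Pi_{\dot a}\circ X\rangle+f_3. \tag{5.9}$$

Replace the unknown $\dot\chi$ by the oscillating function $\psi$ defined by
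$$\frac{\nu}{\nu_\lambda}\psi=\dot\chi-\tilde b-\eta_0(\chi)+\langle b\rangle\tilde\chi. \tag{5.10}$$
Since $\nu_\lambda=\nu$ near $s_*$, we have $\mathcal D_\lambda(\nu\psi/\nu_\lambda)=\mathcal D\psi+e_\lambda\nu\psi\,ds$, where $e_\lambda(s)$ is smooth and $O(|\lambda|)$.

Using these identities, and (4.14) for $\nu_\lambda$, the second modified equation becomes
$$\begin{aligned}
&L_V\big(gL_V(\zeta/\chi)+i_{\zeta/\chi}d\alpha\big)-dh-\mathcal D\psi+d\Pi_{\dot a}\\
&\qquad+(1+\partial_s\nu_\lambda)\big(\tilde b\,ds+\langle b\rangle\mathcal D_\lambda\tilde\chi\big)-e_\lambda\nu\psi\,ds
=f_2-\mathcal Cf_3-\mathcal K(\dot c,\dot a),
\end{aligned} \tag{5.11}$$
where
$$\mathcal K(\dot c,\dot a)=\mathcal C\big(\dot c+\langle\Pi_{\dot a}\circ X\rangle\big)+d(\Pi_{\dot a}\circ X-\Pi_{\dot a})^\sim .$$

With $J_1=\langle J\rangle/\chi$, the first modified equation says that $\operatorname{div}(J_1\zeta)-f_1$ is invariant. Since $\operatorname{div}\zeta$ is oscillating, this is equivalent to
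$$\operatorname{div}\zeta=\mathcal P\big(f_1-\zeta(J_1)\big),\qquad \mathcal P\phi=\frac1{J_1}\Big(\phi-\frac{\langle\phi/J_1\rangle}{\langle1/J_1\rangle}\Big). \tag{5.12}$$

**Solution.** For the moment, replace the argument of $\mathcal K$ by a given $\mathbf t\in\mathbb C^3$. Apply $L_V^{-2}$ to (5.11). Its first term becomes
$$(g\zeta/\chi)^\sim+L_V^{-1}\big(i_{\zeta/\chi}d\alpha-(L_Vg)\zeta/\chi\big)^\sim,$$
which contains no derivative of $\zeta$.

Put $U=(\zeta,L_V^{-2}(\nu\psi))$. Then (5.11)–(5.12) is the model system with data $F+\mathcal AU$, where
$$F=\big(\mathcal Pf_1,\ L_V^{-2}(f_2-\mathcal Cf_3-\mathcal K\mathbf t)\big).$$
The operator $\mathcal A$ is a finite sum of compositions of multiplications, averages and $L_V^{-1}$. Each summand contains a coefficient that vanishes at $(Y,\varepsilon,\lambda)=0$.

By (5.1) and (5.2), one choice of $\delta$ gives, for all $l$,
$$\|T\mathcal AU\|_0\le\tfrac12\|U\|_0,\qquad |T\mathcal AU|_l\le\tfrac12|U|_l+C_l(1+\|Y\|_{l+d})\|U\|_0 .$$
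Thus $U=\sum_{j\ge0}(T\mathcal A)^jTF$ converges in every norm, and
$$\|U\|_l\le C_l(\|F\|_l+\|Y\|_{l+d}\|F\|_0).$$
Proposition 6 also supplies $\psi$ and $\dot a$, with a fixed loss of derivatives. By $I$-symmetry, the four multipliers combine into a term $d\Pi_{\dot a}$.

An invariant function is constant on the axis. Choose $\dot c$ so that the right side of (5.9) vanishes there. The map $\mathbf t\mapsto(\dot c,\dot a)$ is affine. Its linear part is small, because $\mathcal K=0$ at $Y=0$. Take its unique fixed point.

Finally, define $h_0$ by (5.9), put
$$\eta_0(y,z)=\int_0^1(\nabla_yh_0)(ty,z)\,dt,$$
and recover $\dot\chi$ from (5.10). The field $\eta_0$ is invariant and satisfies $\eta_0(s)=h_0$. Since $w_\mu(y)\le w_\mu(ty)$, Sobolev's inequality on the disc gives $\|\eta_0\|_l\le C_l\|h_0\|_{l+3}$.

Every step is holomorphic and loses a fixed number of derivatives. This proves (5.5), and (5.8) gives (5.6). ∎

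## 6. The nonlinear problem

Put $Y_*=(\zeta_*,\psi_*,0,0)$. By (5.7), $D\mathcal F(0)Y_*=0$ when $\varepsilon=\lambda=0$.

**Proposition 8.** For small $(\tau,\varepsilon,\lambda)\in\mathbb C^4$ there is a solution $Y(\tau,\varepsilon,\lambda)$ of $\mathcal F=0$. It is holomorphic in every norm and real for real parameters. Moreover:

* $Y(0,0,\lambda)=0$ and $\partial_\tau Y(0,0,0)=Y_*$;
* if $\tau=0$, then $Y$ is independent of $z$ and $a_2=0$;
* if $\varepsilon=0$, then $a_1=0$.

*Proof.* Starting from $Y_0=\tau Y_*$ and $t_0\ge2$, set
$$Z_j=\mathcal R(Y_j)\mathcal F(Y_j),\qquad Y_{j+1}=Y_j-S_{t_j}Z_j,\qquad t_{j+1}=t_j^{5/4}.$$
Write $M_j(l)=1+\|Y_j\|_l$. As long as $\|Y_j\|_{2d}<\delta/2$, estimates (5.4) and (5.5) give, for $l\ge2d$,
$$\|\mathcal F(Y_j)\|_{l-d}+\|Z_j\|_{l-2d}\le C_lM_j(l),\qquad M_{j+1}(l)\le C_lt_j^{2d}M_j(l).$$
Since $\prod_{i<j}t_i\le t_j^4$, it follows that
$$M_j(l)\le C_lt_j^{9d}, \tag{6.1}$$
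with new constants independent of $t_0$.

Suppose that $\|\mathcal F(Y_j)\|_0\lesssim t_j^{-A}$ for some $A\ge9d$, and take $l\ge2A+12d$. Then $2d/(l-d)\le1/8$. Interpolation with (6.1), and the smoothing estimate, give
$$\|\mathcal F(Y_j)\|_{2d}+\|Z_j\|_d\lesssim t_j^{-3A/4},\qquad \|Z_j-S_{t_j}Z_j\|_d\lesssim t_j^{12d-l}\le t_j^{-2A}.$$
Taylor's formula and (5.6) now yield
$$\|\mathcal F(Y_{j+1})\|_0\lesssim t_j^{-3A/2}=t_{j+1}^{-6A/5},\qquad \|Y_{j+1}-Y_j\|_{2d}\lesssim t_j^{d-3A/4}. \tag{6.2}$$

Take $A=9d$, then $t_0$ large, and then the parameters small. By induction, (6.2) gives $\|\mathcal F(Y_j)\|_0\le t_j^{-9d}$ and $\|Y_j\|_{2d}<\delta/2$ for all $j$.

Applying (6.2) repeatedly, the residuals in $\|\cdot\|_0$ and the increments in $\|\cdot\|_{2d}$ decay faster than every power of $t_j$. Interpolation with (6.1) gives convergence in every norm, uniformly on one parameter neighborhood. The limit solves $\mathcal F=0$, is holomorphic, and is real for real parameters.

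If $\tau=\varepsilon=0$, all iterates vanish. If $\varepsilon=\lambda=0$, induction gives $Y_j=\tau Y_*+O(\tau^2)$. The derivatives converge by Cauchy's formula, so $\partial_\tau Y(0,0,0)=Y_*$.

Every operation defining $\mathcal F$, $\mathcal R$ and $S_t$ preserves the class of $z$-independent data with $a_2=0$. When $\varepsilon=0$, every operation also preserves the class of data with $a_1=0$ that are fixed by the screw motions $(\theta,z)\mapsto(\theta-k_*t,z+t)$. The initial point $Y_0$ lies in the second class, and in the first if $\tau=0$. This proves the last two assertions. ∎

We now remove the auxiliary potential.

**Proposition 9.** There is a real-analytic function $\lambda(\tau,\varepsilon)$ near $(0,0)$, with $\lambda(0,0)=0$, along which $a_1=a_2=0$.

*Proof.* By Proposition 8, $a_1=\varepsilon A_1$ and $a_2=\tau A_2$, with $A_1,A_2$ analytic in $(\tau,\varepsilon,\lambda)$. We take the parameters real.

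At $\tau=0$, pair the momentum equation in (2.3) with $\partial_{x_1}$ and integrate by parts. Writing $\hat u_3$ for the orthonormal third component of $u$, we get
$$a_1\int\rho_\lambda\circ X^{-1}\,d\mathrm{vol}=\varepsilon\int\frac{\hat u_3^2+p}{1+\varepsilon x_1}\,d\mathrm{vol}.$$
At $\varepsilon=0$ we have $\hat u_3^2=\rho_\lambda$ and $p=-P_\lambda$. Since $\int P_\lambda\,ds=\int s\rho_\lambda\,ds$,
$$A_1(0,0,\lambda)=\frac{\mathcal T(\rho_\lambda)}{\int\rho_\lambda\,ds}=\frac{\lambda_1}{\int\rho_\lambda\,ds}. \tag{6.3}$$

Next, differentiate $\mathcal F=0$ in $\tau$ at $(0,0,\lambda)$. Let $\zeta=\zeta_*+O(|\lambda|)$ be the oscillating part of $\partial_\tau\xi$. By (5.7), it solves the model system for $\rho_\lambda$, with zero data and potential $A_2\Pi_{(0,1)}$. Pairing with $\rho_\lambda\zeta_*$ over $M$ gives
$$Q^{\rho_\lambda}(\zeta,\zeta_*)=A_2(0,0,\lambda)\int_M\rho_\lambda\nabla\Pi_{(0,1)}\cdot\zeta_* ,$$
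where $Q$ is now integrated over $M$. The integral on the right is positive by (4.6).

The form $Q^\rho$ is linear in $\rho$, and $Q^\rho(\zeta,\zeta_*)=0$. Since equality holds in (4.5) for the kernel element, $Q^\varsigma(\zeta_*)$ is a fixed positive multiple of $W^\varsigma_{k_*}(v_*)$. Hence, for some $C>0$,
$$A_2(0,0,\lambda)=C\sum_{i=1}^2\lambda_iW_{k_*}^{\varsigma_i}(v_*)+O(|\lambda|^2). \tag{6.4}$$

By (6.3), (6.4) and Proposition 5, the map $(A_1,A_2)$ vanishes at the origin, and its $\lambda$-derivative there is triangular and invertible. The implicit function theorem applies. ∎

## 7. Proof of Theorem 1 and Corollary 2

Take $\varepsilon=|k_*|/N$, with $N\ge6$ large, and $\lambda=\lambda(\tau,\varepsilon)$. Then $N\ell=2\pi/\varepsilon$, and
$$x\mapsto\big((\varepsilon^{-1}+x_1)\cos\varepsilon x_3,\ (\varepsilon^{-1}+x_1)\sin\varepsilon x_3,\ -x_2\big)$$
isometrically embeds the $N$-fold cover of the target in $\mathbb R^3$. By Lemma 3 and Proposition 9, we obtain a smooth family of solutions of (1.1) in $C_c^\infty(\mathbb R^3)$. They are invariant under the group $C_N$ of rotations about the vertical axis, and $u_0$ is axisymmetric.

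**Part 1.** The statements about the support, zeros and streamlines follow from $u=X_*(\sqrt{\rho_\lambda}V)$. By Bernoulli's law, $H\circ X$ equals its own average. So $\mathcal F_3=0$ gives
$$H\circ X=-P_\lambda+\rho_\lambda\big(s+\tfrac12+c\big),\qquad \frac{d}{ds}(H\circ X)=-\rho_\lambda\Big(\frac{\Gamma_\lambda}2+\frac{cB_\lambda}{r}\Big).$$
By (2.1), $B_\lambda/r\le9\Gamma_\lambda$. Since $c$ is small, the derivative is negative on $[0,s_*)$.

The level sets of $H$ in $\Omega$ are therefore the images of the sets $\{r=\text{const}\}$, and the maximum at $r=0$ is transversally nondegenerate. The tori are real-analytic because $X$ is analytic in $(\theta,z)$.

**Part 2.** Let $\Sigma$ be the torus with label $r\in(0,R]$, and suppose it is a surface of revolution. A torus has at most one axis of revolution, so $C_N$ preserves that axis. As $N\ge3$, the axis is the vertical one. Then $\partial_{x_3}$ is tangent to $\Sigma$, which means that
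$$\partial_\theta X_1\,\partial_zX_2-\partial_zX_1\,\partial_\theta X_2$$
vanishes identically for this $r$.

On the other hand, $\xi$ is independent of $z$ at $\tau=0$, and $\partial_\tau\xi=\zeta_*$ at $\tau=\varepsilon=0$. By (4.15), the same expression equals
$$r\tau\big(k_*v_*(r)\sin(\theta+k_*z)+O(|\tau|+\varepsilon)\big),$$
uniformly in $r$. Since $\min v_*>0$, this is a contradiction for small $\varepsilon$ and small $\tau\ne0$.

Now suppose that a Killing field $Z$ commutes with $u$ on a ball in $\Omega$. On that ball it preserves $\nabla H=u\times\operatorname{curl}u$, so $Z\cdot\nabla H$ is constant there.

Let $\Sigma$ be a regular level torus meeting the ball. The restriction of $Z\cdot\nabla H$ to $\Sigma$ is analytic, because $X$ and $DX$ are analytic in $(\theta,z)$. Hence it is constant on all of $\Sigma$. The flux of $Z$ through $\Sigma$ vanishes, so this constant is zero.

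Thus $Z$ is tangent to the compact surface $\Sigma$. A nonzero Killing field with this property generates rotations, which we have just excluded. So $Z=0$.

**Part 3.** The helicity form $u^\flat\wedge du^\flat$ pulls back to $\rho_\lambda\,\alpha\wedge d\alpha$, and $\alpha\wedge d\alpha$ is close to twice the volume form. So the helicity is nonzero, and no orientation-reversing isometry maps $u$ to $\pm u$.

The group preserving $u$ is compact, and it is finite by Part 2. A finite rotation group containing $C_N$, with $N\ge6$, is cyclic or dihedral about the same axis. A half-turn about a horizontal axis reverses the toroidal component of $u$, which is positive in the interior of $\Omega$. So the group is $C_{jN}$ for some $j\ge1$.

The core curve is a graph over the toroidal angle. By (4.15), its meridional projection is
$$(X_1,X_2)(0,z)=x^0+\tau\big(v_*(0)(\cos k_*z,-\sin k_*z)+O(|\tau|+\varepsilon)\big), \tag{7.1}$$
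where $x^0$ is constant. In one period this curve has winding number $\pm1$ about $x^0$. Invariance under $C_{jN}$ makes that winding number divisible by $j$. Thus $j=1$. ∎

**Proof of Corollary 2.** Take $\mathbf B=u_\tau$ and $\mathsf p=\mathrm{const}-H$. Only non-isolation remains to be proved.

By Part 3, a similarity relating two members with $\tau\ne0$, up to a constant factor, preserves the vertical axis. Consider the variance of the height along the core curve, with respect to arclength, divided by the square of the length of that curve. This quantity is invariant under such similarities. It is real-analytic in $\tau$, vanishes at $\tau=0$, and is positive for $\tau\neq0$ by (7.1). It is therefore constant on no interval, so every member is a limit of inequivalent members. ∎
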